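\documentclass{article}

\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}
\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}

\numberwithin{equation}{section}
\newcommand*{\e}[1]{\mathrm e^{#1}}
\newcommand*{\om}{\omega}
\newcommand*{\vp}{\varphi}
\newcommand*{\vr}{\varrho}
\newcommand*{\ve}{\varepsilon}
\newcommand*{\te}{\theta}
\newcommand*{\la}{\lambda}
\newcommand*{\al}{\alpha}
\newcommand*{\de}{\delta}
\newcommand*{\ka}{\kappa}
\newcommand*{\ga}{\gamma}
\newcommand*{\Rb}{\mathbb R}
\newcommand*{\Zb}{\mathbb Z}
\newcommand*{\Hc}{\mathcal H}
\newcommand*{\Ev}{{\bf E}}
\newcommand*{\Pv}{{\bf P}}

\begin{document}

\title{Perturbed exclusion has sharp shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
 \dots even though it is in general neither attractive nor solvable, and its stationary distributions are unknown. Given \(\de>0\), we consider all sufficiently small finite range perturbations of asymmetric simple exclusion that conserve particles. We prove that any two equilibria whose densities differ by at least \(\de\) are joined by a shock of tight width, travelling at the Rankine-Hugoniot velocity. Outside a finite window the configuration agrees exactly with two independent equilibrium evolutions. The shock forgets its initial shape in finite time, and has a stationary distribution in its own frame. We also show that several shocks move and merge as the conservation law predicts.
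\end{abstract}

\section{Introduction}

On the Euler scale the density of a driven particle system is expected to solve a conservation law, and solutions of such laws have jumps. For attractive systems this limit is a theorem, see Rezakhanlou \cite{rez} and Bahadoran, Guiol, Ravishankar and Saada \cite{bgrs}. It only tells us that a shock is spread over \(o(t)\) sites at time \(t\). The physical picture is much stronger: a shock should be an object of microscopic size at a random location, with undisturbed equilibrium on both sides.

For the asymmetric simple exclusion process (ASEP) this picture was established by Ferrari, Kipnis and Saada \cite{fks} and Ferrari \cite{fer}, who located the shock using second class particles. Derrida, Lebowitz and Speer \cite{dls} computed the distribution seen from there. For special pairs of densities it is a product, and Belitsky and Sch\"utz \cite{bs} showed that product shocks with these densities perform random walks. Exact solutions of this kind exist in the exponential bricklayers process as well, see Bal\'azs \cite{bal} and Bal\'azs et al.\ \cite{bfkr}, and \cite{semi} for recent work with boundaries. Our starting point is the paper of Bal\'azs, Duffy and Pantelli \cite{bdp}, which adds the totally asymmetric q-zero range process to this list. It also shows how rigid the phenomenon is: among attractive nearest neighbour zero range processes it needs one special form of the rates, and one special size of the jump.

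This raises the question of what survives when the rates are no longer special. Finite width, the Rankine-Hugoniot velocity and the merging of shocks ought not to depend on an algebraic identity. Outside the solvable models little seems to be known. For the shock between the empty and the full state, blocking measures were constructed by Ferrari, Lebowitz and Speer \cite{fls} and by Bramson and Mountford \cite{bm}. Dunlap and Ryzhik \cite{dr} found stationary shocks between the non-explicit equilibria of a stochastic Burgers equation, where a comparison principle and the Cole-Hopf transform are available. A generic driven lattice gas, such as that of Katz, Lebowitz and Spohn \cite{kls} with Metropolis rates, has none of this structure. Its stationary distributions are unknown. It need not be attractive, in which case one second class particle can give birth to others. Even its hydrodynamic limit is open.

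In this work we prove that shocks are sharp in \emph{every} conservative finite range dynamics close enough to ASEP. The perturbation is fixed and does not vanish in any limit. We assume no monotonicity, and nothing about the stationary distributions. To our knowledge this is the first proof of microscopic shocks between non-trivial densities for an open set of particle systems. There is a price: the jump of the density must exceed a threshold, which tends to zero with the size of the perturbation. We do not treat weaker shocks or unbounded occupation numbers, and we do not determine the fluctuations of the shock position.

The proof works with height functions. In totally asymmetric exclusion the dynamics commutes with taking minima of heights; this is the envelope property of Sepp\"al\"ainen \cite{sep}. In ASEP it holds up to a tight error when two heights cross once. That fact comes from the blocking measure argument of \cite{fks}, see also Bal\'azs and Sepp\"al\"ainen \cite{bse}, and Aggarwal, Corwin and Hegde \cite{ach} for approximate envelope properties. We show that a one-sided consequence of it is stable under perturbations. This consequence says that disagreements between two evolutions, however much they multiply, are swept into the shock. A wide shock therefore halves its width in a time proportional to that width. We iterate this over all scales, using only an ergodic theorem to control the two equilibria. Marking the shock by the crossing of two heights, and tilting the measure to make this frame stationary, follows \cite{dr}.

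Section \ref{sc:model} sets up the model, Section \ref{sc:res} contains the results and Section \ref{sc:pf} their proofs.

\section{Perturbed exclusion process}\label{sc:model}

Fix \(\frac12<p\le1\) and an integer \(R\ge1\). A \emph{rule} is a stochastic matrix \(\pi\) on \(\{0,1\}^{[-R,R]}\) that conserves the number of particles. Let \(\pi_i\) be the operator that resamples the sites \([i-R,\,i+R]\) according to \(\pi\). For \(0\le\ve\le1\) our process on \(\{0,1\}^\Zb\) has generator
\begin{equation}
 L\vp(\om)=\sum_i\bigl[p\,\om_i(1-\om_{i+1})+(1-p)\om_{i+1}(1-\om_i)\bigr]\bigl[\vp(\om^{i,i+1})-\vp(\om)\bigr]+\ve\sum_i\bigl[\pi_i\vp(\om)-\vp(\om)\bigr],\label{eq:gen}
\end{equation}
where \(\om^{i,i+1}\) is \(\om\) with the two occupation numbers exchanged.

This form is general. Take any translation invariant conservative dynamics of range \(R\) whose rates are within a small \(\ga\) of those of ASEP. Subtracting \(1-C\ga\) times the ASEP generator leaves non-negative rates of order \(\ga\). After a constant time change we thus have \eqref{eq:gen} with \(\ve=O(\ga)\). Long jumps, simultaneous jumps and speed changes are all allowed. In particular, the nearest neighbour driven Ising lattice gas \cite{kls} with Metropolis rates is covered at any fixed non-zero drive and weak enough interaction of either sign.

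We describe configurations by \emph{height functions} \(h\in\Zb^\Zb\), with \(\om_i=h_{i-1}-h_i\). The height \(h_i\) goes up or down by one when a particle crosses the bond \((i,\,i+1)\) to the right or to the left. The \emph{noise} at site \(i\) consists of three independent Poisson processes:
\begin{itemize}
 \item \emph{right arrows} of rate \(p\), which replace \(h_i\) by \(\min(h_{i-1},\,h_{i+1}+1)\);
 \item \emph{left arrows} of rate \(1-p\), which replace \(h_i\) by \(\max(h_{i-1}-1,\,h_{i+1})\);
 \item \emph{marks} of rate \(\ve\), each carrying a uniform variable that is used to perform \(\pi_i\).
\end{itemize}
A mark at \(i\) reads the heights on \([i-R-1,\,i+R]\), and changes those on \([i-R,\,i+R-1]\) by at most \(R\). All updates commute with adding an integer constant to \(h\). Call a site \emph{still} during a time interval if it has no arrows, and there are no marks within distance \(R+1\) of it. Its height is then frozen, and the two sides of it evolve autonomously. Still sites exist for any bounded time interval, so the construction is well defined.

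Arrows preserve the pointwise order of heights, but marks in general do not. However, the \emph{lowest rule}, which packs all particles of the block to the left, gives a bound. If \(b\) follows the lowest rule, \(h\) follows any rule with the same noise, and \(b\le h\) initially, then \(b\le h\) for all times. Packing to the right gives the \emph{highest rule} and the opposite bound.

With \(\al:=2p-1\), the flux of ASEP is \(\Hc(\vr)=\al\vr(1-\vr)\). A \emph{line of density} \(\vr\in[0,1]\) is a function
\[
 \ell(x,\,t)=\text{const}-\vr x+\Hc(\vr)t.
\]

An \emph{equilibrium} is an extreme point \(\nu\) of the set of translation invariant stationary distributions of \eqref{eq:gen}. It has a density \(\vr=\Ev\om_0\) and a current \(J=\Ev[h_0(1)-h_0(0)]\). We do not know whether \(\vr\) determines \(\nu\), or even \(J\), and we will not need this. The stationary evolution in \(\nu\), run for all \(t\in\Rb\), satisfies
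\begin{equation}
 h_i(t)-h_0(0)=Jt-\vr i+o(|i|+|t|)\qquad\text{a.s.\ as }|i|+|t|\to\infty.\label{eq:shape}
\end{equation}
Indeed, by Boivin and Derriennic \cite{bd}, a field on \(\Zb^2\) with stationary ergodic increments that have a finite third moment is a.s.\ linear up to a sublinear error. We apply this to each ergodic component at integer times. The slopes are invariant under all space-time shifts, hence deterministic by extremality of \(\nu\). Between integer times the height changes by at most \(R\) times a Poisson variable, and Borel-Cantelli completes \eqref{eq:shape}.

\section{Sharp shocks}\label{sc:res}

We start with a single shock. Take equilibria \(\nu^-\), \(\nu^+\) of densities \(\vr^-<\vr^+\) and currents \(J^-\), \(J^+\). Under \(\Pv\), let \(h^-\) and \(h^+\) be \emph{independent} stationary evolutions in these equilibria for \(t\in\Rb\), each with its own noise, and \(h_0^\pm(0)=0\). Their first crossing point
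\[
 X(t):=\min\{i\,:\,h^+_i(t)=h^-_i(t)\}
\]
is finite by \eqref{eq:shape}. We will see that \(\Pv\{X(0)=0\}>0\), and write \(\Pv^0:=\Pv\{\,\cdot\,|\,X(0)=0\}\).

Form a new noise by taking, at time \(t\), the noise of \(h^-\) on sites \(i<X(t-)\) and that of \(h^+\) on sites \(i\ge X(t-)\). This choice is predictable, so for \(t\ge0\) the new noise has the original Poisson law. Any height process \(h\) driven by it is therefore a realisation of \eqref{eq:gen}. Define its \emph{width} by
\[
 W(t):=\min\bigl\{w\ge0\,:\,h_i(t)=h^-_i(t)\text{ for all }i\le X(t)-w,\quad h_i(t)=h^+_i(t)\text{ for all }i\ge X(t)+w\bigr\}.
\]
We call \(h\) a \emph{shock} if \(W(0)<\infty\) a.s. Here \(h(0)\) can be any function of the history up to time 0 and of independent extra randomness. The basic example is \(h_i(0)=h^-_i(0)\) for \(i\le0\) and \(h_i(0)=h^+_i(0)\) for \(i\ge0\). Under \(\Pv\) this is the process started from \(\nu^-\) on the left and, independently, \(\nu^+\) on the right of the origin.

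The shock can also be located from the configuration alone. Let \(Y(\om)\) be the leftmost maximiser of \(i\mapsto h_i+\frac12(\vr^-+\vr^+)i\). The configuration seen from \(Y\) is a Markov process.

\begin{tm}\label{tm:single}
 For all \(p\), \(R\) and \(\de>0\) there is an \(\ve_0>0\) such that the following hold for every \(\ve\le\ve_0\), every rule, and any two equilibria with \(\vr^+-\vr^-\ge\de\).
 \begin{enumerate}
  \item\label{it:tight} For every shock the widths \(W(t)\), \(t\ge0\), form a tight family.
  \item\label{it:rh} Almost surely \(X(t)/t\to V:=(J^+-J^-)/(\vr^+-\vr^-)\).
  \item\label{it:forget} Any two shocks agree on all of \(\Zb\) from an a.s.\ finite time on.
  \item\label{it:stat} There is a stationary distribution \(\mu\) for the process seen from \(Y\) such that under \(\Pv^0\), for every shock, the law of \(\om(t)\) seen from \(Y\) converges to \(\mu\) in total variation. The differences \(Y(\om(t))-X(t)\) are tight.
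  \item\label{it:exp} Suppose in addition that \(\nu^\pm\{|\om_1+\dots+\om_n-\vr^\pm n|>\ga n\}\) decay exponentially in \(n\) for each \(\ga>0\). Then \(\limsup_{t\to\infty}\Pv^0\{W(t)>n\}\le C\e{-cn}\) with some \(C,c>0\).
 \end{enumerate}
\end{tm}
Some comments are in order.
\begin{enumerate}
 \item The agreement outside the window is exact, site by site. The shock leaves no trace in the two phases, and these evolve independently of each other.
 \item This is the Rankine-Hugoniot formula with the true, unknown currents of the perturbed model.
 \item The internal structure of the shock is thus a function of the two incoming phases and their noise.
 \item Total variation is meant on the whole line. The measure \(\mu\) takes the place of the explicit shock measures of \cite{dls,bal,bdp}. The conditioning in \(\Pv^0\) plays the role of conditioning on a second class particle at the origin.
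 \item No mixing assumption is made in the first four statements.
\end{enumerate}

Next we turn to several shocks. Take equilibria \(\nu^1,\dots,\nu^m\) with densities \(\vr^k\) and currents \(J^k\), and points \(-\infty=x_0<x_1<\dots<x_m=\infty\). Let \(\eta^k(0)\) be independent with laws \(\nu^k\), and let \(\om(0)\) agree with \(\eta^k(0)\) on \((Nx_{k-1},\,Nx_k]\). Run all these processes with one common noise. Put
\[
 \la^k(x,\,t)=c_k-\vr^kx+J^kt,\qquad\text{where }c_1=0\text{ and }\la^k(x_k,\,0)=\la^{k+1}(x_k,\,0).
\]
The corners of \(\min_k\la^k\) move at the Rankine-Hugoniot velocities, and merge when they meet.

\begin{tm}\label{tm:multi}
 Let \(\ve\le\ve_0(p,R,\de)\) and \(\vr^{k+1}-\vr^k\ge\de\) for all \(k\). Fix \(t\ge0\) and a closed, possibly unbounded interval \(I\) on which \(\la^k(\cdot,\,t)<\la^j(\cdot,\,t)\) for all \(j\ne k\). Then
 \[
  \Pv\bigl\{\om_i(Nt)=\eta^k_i(Nt)\text{ for all }i\in NI\bigr\}\to1\qquad\text{as }N\to\infty.
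 \]
\end{tm}
In particular the rescaled density converges to \(-\partial_x\min_k\la^k\), before and after collisions.

Finally, there are plenty of equilibria to which these theorems apply.
\begin{pr}\label{pr:eq}
 For each \(\ga>0\) the following holds for all small enough \(\ve\) and every rule. Each equilibrium has \(|J-\Hc(\vr)|\le\ga\), and each number in \([0,1]\) is within \(\ga\) of the density of an equilibrium.
\end{pr}

\section{Proofs}\label{sc:pf}

A statement holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most \(C\e{-cT}\). The constants may depend on \(p\), \(R\) and the parameter \(\ka\) or \(\de\), but not on the rule, the small \(\ve\), or the initial data. We may thus take \(T\) large, and we ignore the rounding of multiples of \(T\) to integers. We assume \(4R^2\ve\le1\) throughout.

\begin{lm}\label{lm:speed}
 Fix an interval \(I\) and two processes with the same rule. The following implication holds w.o.p. If their heights agree on \(I\) at time 0 and their noises agree on \(I\) during \([0,T]\), then their heights agree during \([0,T]\) at all sites at distance at least \(3T\) from the complement of \(I\).
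\end{lm}
\begin{proof}
 At each end of \(I\), disagreements stay behind a front that starts \(R\) sites inside \(I\) and is driven by the noise of the first process. This front advances by one at rate 1, and by at most \(2R\) at rate \(2R\ve\). It is a compound Poisson process of speed at most 2.
\end{proof}

For a height function \(f\) and a site \(a\), define its two \emph{cuts} by emptying the sites to the right of \(a\), or filling up the others:
\[
 f^<_i:=f_{\min(i,a)},\qquad f^>_i:=f_{\max(i,a)}+(a-i)^+.
\]
Then \(f=\min(f^<,\,f^>)\). The next lemma is about ASEP only, and is a form of the argument of \cite{fks}.

\begin{lm}\label{lm:cut}
 Evolve \(f\), \(f^<\), \(f^>\) for time \(t\) with the same arrows and no marks. Then \(d:=f^>-f^<\) satisfies \(d_{i-1}-d_i\in\{0,1\}\), and there is an integer random variable \(K\ge0\) such that
 \begin{equation}
  0\le f^<_i-f_i\le(K-d_i)^+\qquad\text{for all }i.\label{eq:cut}
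 \end{equation}
 Here \(\Pv\{K\ge k\}\le C\e{-ck}\) with constants that depend on \(p\) only.
\end{lm}
\begin{proof}
 The occupation numbers satisfy \(\om^<\le\om\le\om^>\) initially, and arrows keep this order. The steps of \(d\) sit at the second class particles \(\om^>-\om^<\). Give the one at site \(i\) the label \(-d_i\). Labels increase from left to right and are carried along by the particles. Colour label \(n\) by \(\chi_n=1\) if its site is occupied in \(\om\), and by \(\chi_n=0\) otherwise. Initially \(\chi_n={\bf1}\{n\ge1\}\), and we assign these colours permanently to any unused labels. At all times
 \begin{equation}
  f^<_i-f_i=\sum_{n\le-d_i}\chi_n,\label{eq:col}
 \end{equation}
 as the two sides have the same increments and vanish far to the left.

 Colours change only when labels \(n\) and \(n+1\) are on neighbouring sites. A right arrow between them turns \((1,0)\) into \((0,1)\), and a left arrow does the opposite. These arrows do not affect the pair \((\om^<,\,\om^>)\), so they are still Poisson given the trajectory of this pair. Let \(K(\chi)\) be the number of pairs \(m<n\) with \(\chi_m=1\), \(\chi_n=0\), and put \(r=(1-p)/p<1\). The weights \(r^{K(\chi)}\) are reversible for the exchanges at each pair \((n,\,n+1)\) separately. They dominate the initial law, hence also the law at time \(t\). The colourings with \(K(\chi)=k\) correspond to the partitions of \(k\), whose number is subexponential. This gives the tail bound for \(K:=K(\chi)\). Finally \(\chi_n=0\) for \(n\le-K\), so \eqref{eq:col} implies \eqref{eq:cut}.
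\end{proof}

We now come to the main step. It says that two perturbed evolutions can only disagree where they are nearly above a barrier.

\begin{lm}\label{lm:key}
 Let \(\ka>0\), and let \(\ve\) be small enough. Let \(f\) and \(g\) follow the same rule and \(b\) the lowest rule, all with the same noise. Suppose that initially
 \[
  f=g\text{ on }(-\infty,\,a],\qquad\min(f,\,g)\ge b\text{ on }[a,\,\infty).
 \]
 Then for each \(t\le T\), w.o.p.\ there is a site \(a^*\) such that at time \(t\)
 \[
  f=g\text{ on }(-\infty,\,a^*],\qquad\min(f,\,g)\ge b-\ka T\text{ on }[a^*,\,\infty).
 \]
\end{lm}
\begin{proof}
 Consider first one time block of length at most \(\tau\), a constant to be chosen. We find a site \(a'\) and a loss \(\xi\) such that the hypothesis holds at the end of the block with \(a'\) and \(b-\xi\).

 Let \(j_-\le a<j_+\) be the nearest sites that are still during the block, and \(D=j_+-j_-\). At the end of the block, \(f=g\) on \((-\infty,\,j_-]\) and \(\min(f,\,g)\ge b\) on \([j_+,\,\infty)\). Let \(B\) be the event that there is a mark in \([j_-,\,j_+]\) during the block. On \(B\) we take \(a'=j_-\). Differences of height functions are 1-Lipschitz, so the loss is at most \(D\).

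 Off \(B\), the evolutions of \(f\), \(g\), \(b\) on \([j_-,\,j_+]\) are the same as if all marks on \(\Zb\) were erased. Cut the initial \(f\) and \(g\) at \(a\), and evolve the cuts by the arrows alone. Then \(f^<=g^<\). Both \(f^>\) and \(g^>\) are above \(b\) everywhere initially, hence on \([j_-,\,j_+]\) at the end of the block. Let \(K\) be the larger of the two variables that Lemma \ref{lm:cut} gives for \(f\) and \(g\).

 If \(f=g\) on \((-\infty,\,j_+]\) at the end of the block, take \(a'=j_+\) with no loss. Otherwise let \(a'+1\in(j_-,\,j_+]\) be the first site where they differ. One of them, say \(g\), differs there from \(f^<=g^<\). By \eqref{eq:cut}, \(g^>-g^<\le K-1\) at \(a'+1\), and therefore \(g^>-g^<\le K\) on \([a',\,\infty)\). Thus on \([a',\,j_+]\)
 \[
  f^<=g^<\ge g^>-K\ge b-K.
 \]
 By \eqref{eq:cut} again, \(f\ge\min(f^<,\,f^>-K)\ge b-K\) on this interval, and the same holds for \(g\). In all cases \(\xi=K+D{\bf1}_B\) will do.

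 The variable \(K\) has exponential tails, and mean at most \(C_0\) independently of \(\tau\). Fix \(\tau=2(C_0+2)/\ka\). Stillness is a finitely dependent property of positive probability, so \(D\) has exponential tails uniformly in \(\ve\le1\). Also \(\Pv(B)\le\Pv\{D>n\}+(2n+1)\tau\ve\) for all \(n\). Hence \(\Ev D{\bf1}_B\le1\) for small \(\ve\), and there is a \(\la>0\) such that \(\Ev\e{\la\xi}\le\e{\la(C_0+2)}\) whatever the state at the start of the block.

 Divide \([0,t]\) into at most \(T/\tau+1\) blocks and iterate, using that the dynamics commutes with constants. The total loss exceeds \(\ka T\) with probability at most \(\exp\{\la(C_0+2)(T/\tau+1)-\la\ka T\}=C\e{-\la\ka T/2}\).
\end{proof}

\begin{lm}\label{lm:lines}
 Let \(\ka>0\), and let \(\ve\) be small enough. Fix \(i\in\Zb\) and \(t\le T\).
 \begin{enumerate}
  \item If \(h(0)\le\ell(\cdot,\,0)\) on \([i-3T,\,i+3T]\) for a line \(\ell\), then w.o.p.\ \(h_i(t)\le\ell(i,\,t)+\ka T\).
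  \item If \(h(0)\ge\min_k\ell_k(\cdot,\,0)\) on that interval for at most three lines \(\ell_k\), then w.o.p.\ \(h_i(t)\ge\min_k\ell_k(i,\,t)-\ka T\).
 \end{enumerate}
\end{lm}
\begin{proof}
 It is enough to obtain a fixed multiple of \(\ka T\) as the error. By Lemma \ref{lm:speed} we can replace \(h(0)\) outside the interval by its lowest, resp.\ highest extension, and so assume the inequalities on all of \(\Zb\).

 Let \(\ell\) have density \(\vr\). Let \(u\) be the ASEP driven by the arrows, started from the Bernoulli(\(\vr\)) distribution with \(u_i(0)=\lfloor\ell(i,\,0)\rfloor\). Write \(\bar\jmath(s)\) for the average, over the \(T\) bonds to the right of \(i\), of the right jump rate minus the left jump rate. Its mean is \(\Hc(\vr)\). Jensen's inequality, stationarity and Hoeffding's bound for 1-dependent variables give
 \[
  \Ev\exp\Bigl\{\la\int_0^t\bigl(\bar\jmath(s)-\Hc(\vr)\bigr)\,\mathrm ds\Bigr\}\le\Ev\exp\bigl\{\la t\bigl(\bar\jmath(0)-\Hc(\vr)\bigr)\bigr\}\le\e{C\la^2T}\qquad(\la\in\Rb).
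 \]
 The average growth of \(u\) over these bonds is \(\int_0^t\bar\jmath(s)\,\mathrm ds\) plus a martingale that makes jumps of size \(1/T\) at rate at most \(T\). So w.o.p.\ it is within \(\ka T\) of \(\Hc(\vr)t\). At both times 0 and \(t\), w.o.p.\ \(|u_j-u_i+\vr(j-i)|\le\ka T\) for all \(|j-i|\le3T\). Therefore \(|u_i(t)-\ell(i,\,t)|\le4\ka T\) w.o.p.

 Suppose next that \(h(0)\) is within 1 of \(\ell(\cdot,\,0)\). After an arrow at \(j\), the value of \(|h_j-u_j|\) is at most the larger of its values at \(j-1\) and \(j+1\). Hence there is a path running backwards in time from \((i,\,t)\), and stepping to a neighbour at every arrow it meets, such that
 \[
  |h_i(t)-u_i(t)|\le|h_j(0)-u_j(0)|+RM.
 \]
 Here \(j\) is the endpoint of the path, and \(M\) counts the marks that can change the height at its current site. Paths split into two at rate 1, and meet such marks at rate \(2R\ve\), so
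 \[
  \Ev\sum_{\text{paths}}\e{\la M}=\exp\bigl\{t+2R\ve(\e\la-1)t\bigr\}.
 \]
 With \(\la=3R/\ka\) and \(\ve\) small this is at most \(\e{2T}\), so w.o.p.\ all paths have \(RM\le\ka T\). They all lie between the leftmost and the rightmost path, which w.o.p.\ stay within \(3T\) of \(i\). We get \(|h_i(t)-\ell(i,\,t)|\le7\ka T\) w.o.p., for every rule. Comparison with the highest and the lowest rule now proves both claims for a single line.

 For several lines, order them by increasing density and use induction on their number. There is a site \(a\) with \(h(0)\ge\ell_1(\cdot,\,0)\) on \((-\infty,\,a]\) and \(h(0)\ge b(0):=\lfloor\min_{k\ge2}\ell_k(\cdot,\,0)\rfloor-1\) on \([a,\,\infty)\). Apply Lemma \ref{lm:key} with \(f=h\), and with \(g\) started from the cut \(h(0)^<\). It gives \(h_i(t)\ge\min(g_i(t),\,b_i(t)-\ka T)\) w.o.p. As \(g(0)\ge\ell_1(\cdot,\,0)\) everywhere, the induction hypothesis bounds both terms.
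\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:eq}]
 By \eqref{eq:shape}, the initial heights of an equilibrium on \([-3T,\,3T]\) are within \(o(T)\) of a line of its density. Lemma \ref{lm:lines} then gives \(|J-\Hc(\vr)|\le\ka\).

 Now fix any \(\vr\in[0,1]\) and start \eqref{eq:gen} from the Bernoulli(\(\vr\)) distribution. A limit point of the time averages of the law is translation invariant and stationary, with mean density \(\vr\). By Lemma \ref{lm:lines} and uniform integrability of \((h_0(T)-h_0(0))/T\), its mean current is at least \(\Hc(\vr)-\ka\). Decompose it into equilibria, with random density \(\vr'\) of mean \(\vr\). By the first part, \(\Ev\Hc(\vr')\ge\Hc(\vr)-2\ka\), that is, \(\al\,\Ev(\vr'-\vr)^2\le2\ka\). It remains to take \(\ka\) small.
\end{proof}

The next lemma shows that a wide shock shrinks. Let \(\Delta:=\vr^+-\vr^-\ge\de\), and let \(\ell^\pm\) be the lines of densities \(\vr^\pm\) with \(\ell^\pm(0,\,0)=0\). They cross along \(x=vt\), where \(v=\al(1-\vr^--\vr^+)\in[-1,1]\). Fix the constants
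\[
 \te=\frac{\al^2\de^3}{1000},\qquad n_0=\Bigl\lceil\frac{100}\te\Bigr\rceil,\qquad\ka=\frac{\al\de^2}{100\,n_0}.
\]

\begin{lm}\label{lm:shrink}
 Let \(\ve\) be small enough, depending on \(p\), \(R\), \(\de\). Let \(h\), \(h^-\), \(h^+\) follow the same rule, each driven by a noise that is Poisson with respect to a common filtration. Then w.o.p.\ the conditions
 \begin{enumerate}
  \item[(a)] \(|h^\pm(0)-\ell^\pm(\cdot,\,0)|\le\ka T\) on \([-20T,\,20T]\),
  \item[(b)] \(h(0)=h^-(0)\) on \([-20T,\,-\te T]\) and \(h(0)=h^+(0)\) on \([\te T,\,20T]\),
  \item[(c)] at each time \(s\le T\), the noise of \(h\) is that of \(h^-\) on \([-20T,\,vs-\te T/10]\), and that of \(h^+\) on \([vs+\te T/10,\,20T]\)
 \end{enumerate}
 together imply that
 \[
  h(T)=h^-(T)\text{ on }[-17T,\,vT-\te T/4],\qquad h(T)=h^+(T)\text{ on }[vT+\te T/4,\,17T].
 \]
\end{lm}
\begin{proof}
 The map \(h_i\mapsto h_{-i}-i\) reflects space and swaps particles with holes. It preserves ASEP, takes rules to rules, and interchanges the two conclusions. So we only prove the first one. Put \(S=T/n_0\), and call the multiples of \(S\) in \([0,T]\) grid times.

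 \emph{Step 1: the initial window is absorbed on the macroscopic scale.} Let \(\bar\ell\) be the line of density \(\bar\vr=\frac12(\vr^-+\vr^+)\) with \(\bar\ell(0,\,0)=0\). By (a), (b) and the Lipschitz property of heights,
 \[
  h(0)\ge\min\bigl(\ell^-,\ \bar\ell-4\te T,\ \ell^+\bigr)(\cdot,\,0)-\ka T\qquad\text{on }[-20T,\,20T].
 \]
 At time \(s\) we have \(\bar\ell=\frac12(\ell^-+\ell^+)+\al\Delta^2s/4\). The middle line thus drops out of the minimum once \(s\ge16\te T/(\al\de^2)\). Let \(s_0\) be the first grid time with this property; then \(s_0\le17\te T/(\al\de^2)\). By Lemma \ref{lm:lines}, w.o.p.\ at all grid times \(s\ge s_0\),
 \begin{equation}
  h(s)\ge\ell^-(\cdot,\,s)-2\ka T\text{ on }[-17T,\,vs],\qquad|h^-(s)-\ell^-(\cdot,\,s)|\le2\ka T\text{ on }[-17T,\,17T].\label{eq:flat}
 \end{equation}

 \emph{Step 2: exact agreement catches up with the shock.} Define
 \[
  a(s):=vs-\max\Bigl(\frac{\te T}5,\ \te T+5s_0-\frac{\al\de}4(s-s_0)\Bigr).
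 \]
 Our constants give \(s_0\le T/2\) and \(\te T+5s_0\le\al\de T/8\), so that \(a(T)=vT-\te T/5\). It is therefore enough to prove, by induction over the grid times \(s\ge s_0\), that w.o.p.
 \begin{equation}
  h(s)=h^-(s)\qquad\text{on }[-20T+3s,\,a(s)].\label{eq:ind}
 \end{equation}
 For \(s=s_0\) this is Lemma \ref{lm:speed} on the interval \([-20T,\,-\te T-s_0]\), as \(a(s_0)\le-\te T-4s_0\).

 Assume \eqref{eq:ind} at time \(s\), and write \(a=a(s)\), \(x=a(s+S)\). Then \(vS\le x-a\le(v+\al\de/4)S\). Since \(a+6S\le vs-S-\te T/10\), condition (c) shows that the noises of \(h\) and \(h^-\) agree on \([-20T,\,a+6S]\) during \([s,\,s+S]\). Lemma \ref{lm:speed} gives \eqref{eq:ind} at time \(s+S\) as far as site \(a-3S\), and we have to extend it to \(x\).

 At time \(s\), let \(f\) and \(g\) be the highest extensions to \(\Zb\) of \(h(s)\) and \(h^-(s)\) restricted to \([a-6S,\,a+6S]\). Run both with the noise of \(h\). By Lemma \ref{lm:speed}, w.o.p.
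 \begin{equation}
  f=h\quad\text{and}\quad g=h^-\qquad\text{on }[a-3S,\,a+3S]\text{ at time }s+S.\label{eq:loc}
 \end{equation}
 Let \(\ell\) be the line of density \(\bar\vr\) with \(\ell(a,\,s)=\ell^-(a,\,s)-2\ka T\). Start \(b\) from \(\lfloor\ell(\cdot,\,s)\rfloor\) at time \(s\), with the lowest rule and the noise of \(h\). At time \(s\) we have \(f=g\) on \((-\infty,\,a]\) by \eqref{eq:ind}, and \(\min(f,\,g)\ge b\) on \([a,\,\infty)\) by \eqref{eq:flat}. As \(\Hc(\bar\vr)-\Hc(\vr^-)=\frac\Delta2(v+\frac{\al\Delta}2)\),
 \[
  \ell(x,\,s+S)-\ell^-(x,\,s+S)=\frac\Delta2\Bigl[\Bigl(v+\frac{\al\Delta}2\Bigr)S-(x-a)\Bigr]-2\ka T\ge\frac{\al\de^2S}8-2\ka T\ge10\ka T.
 \]
 Lemma \ref{lm:lines} for \(b\), together with \eqref{eq:flat} and \eqref{eq:loc} for \(g\), now gives \(b_x-g_x\ge7\ka T\) at time \(s+S\), w.o.p. The site \(a^*\) of Lemma \ref{lm:key} must then lie to the right of \(x\). So \(f=g\) on \((-\infty,\,x]\), and \eqref{eq:loc} completes the induction step. There are at most \(n_0\) steps in total.
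\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:single}]
 Statement \ref{it:rh} is immediate from \eqref{eq:shape}.

 \emph{The frame of the shock.} Put \(d=h^+-h^-\), and call \(i\) a \emph{ladder site} at time \(t\) if \(d_i(t)<d_j(t)\) for all \(j<i\). The function \(d(t)\) goes from \(+\infty\) to \(-\infty\) by steps of size at most one. Each integer is therefore its value at exactly one ladder site, and \(X(t)\) is the ladder site of value 0. By translation invariance the origin is a ladder site at time 0 with positive probability, and this is the event \(\{X(0)=0\}\).

 By the \emph{picture} seen from \((i,\,t)\) we mean the height increments and the noises of \(h^\pm\), with the space-time origin moved to \((i,\,t)\). Let \(F\ge0\) be a function of the picture. From each ladder site at time 0, send the mass \(F(\text{picture seen from }(j,\,t))\) to the ladder site \(j\) of the same value at time \(t\). This prescription commutes with translations, so the expected masses leaving and entering the origin are equal. Using time stationarity of \(\Pv\) for the latter, we obtain for all \(t\in\Rb\):
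 \begin{equation}
  \text{under }\Pv^0,\text{ the picture seen from }(X(t),\,t)\text{ has law }\Pv^0.\label{eq:palm}
 \end{equation}
 Under \(\Pv\) restricted to \(\{X(0)=j\}\), the law of the picture seen from \((j,\,0)\) is dominated by \(\Pv^0\). Summing over \(j\), tightness and almost sure statements pass from \(\Pv^0\) to \(\Pv\). From now on we work under \(\Pv^0\).

 \emph{Statement \ref{it:tight}.} Put \(\ga=\ka\te\de/2000\). Take \(\ve\) so small that Lemma \ref{lm:shrink} holds, and that Lemma \ref{lm:lines} and Proposition \ref{pr:eq} hold with error \(\ga/20\). Then \(|V-v|\le2\ga/\de\) and \(|V|\le2\). Let \(G_n(t)\) be the event that, for both signs, all \(i\in\Zb\) and all \(s\le0\),
 \[
  \bigl|h^\pm_{X(t)+i}(t+s)-h^\pm_{X(t)}(t)-J^\pm s+\vr^\pm i\bigr|\le\ga\max(n,\,|i|+|s|).
 \]
 By \eqref{eq:palm}, \(\psi(n):=\Pv^0(G_n(t)^c)\) does not depend on \(t\). By \eqref{eq:shape}, \(\psi(n)\to0\).

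 Let \(T\ge n\) and \(-2T\le s\le0\). On \(G_n(t)\), if \(d(t+s)\) vanishes at \(X(t)+i\), then \(\de|i-Vs|\le2\ga(|i-Vs|+7T)\). In particular
 \begin{equation}
  |X(t+s)-X(t)-Vs|\le28\ga T/\de.\label{eq:X}
 \end{equation}

 Given \(t\ge2n\), put \(T_k=2^{-k}t\) and \(t_k=t-2T_k\). Thus \(t_1=0\) and \(t_{k+1}=t_k+T_k\). Let \(m\) be the index with \(n\le T_m<2n\). For each \(k=1,\dots,m\) apply Lemma \ref{lm:shrink} with \(T=T_k\), conditionally on the history up to time \(t_k\). We place the space-time origin at \((X(t_k),\,t_k)\), and measure heights from the common value of \(h^\pm\) there. On \(G_n(t)\), condition (a) holds with error at most \(60\ga T_k\). By \eqref{eq:X},
 \[
  |X(t_k+s)-X(t_k)-vs|\le58\ga T_k/\de\le\te T_k/20\qquad(0\le s\le T_k),
 \]
 so (c) holds as well. Condition (b) follows from \(W(t_k)\le\te T_k\). Sites farther than \(17T_k\) from the origin are taken care of by Lemma \ref{lm:speed}. Thus on \(G_n(t)\), outside an event of probability \(C\e{-cT_k}\),
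 \[
  W(t_k)\le\te T_k\qquad\text{implies}\qquad W(t_{k+1})\le\te T_k/2=\te T_{k+1}.
 \]
 During the remaining time interval \([t-T_m,\,t]\), the crossing point stays within \(3T_m\) of \(X(t)\) by \eqref{eq:X}. One more use of Lemma \ref{lm:speed} gives \(W(t)\le7T_m\le14n\). Summing the errors,
 \begin{equation}
  \Pv^0\{W(t)>14n\}\le\Pv^0\{W(0)>\te t/2\}+\psi(n)+C\e{-cn}\qquad(t\ge2n).\label{eq:main}
 \end{equation}
 On bounded time intervals \(X\) is a.s.\ bounded, and then so is \(W\) because of still sites. This proves tightness.

 \emph{Statement \ref{it:forget}.} Suppose two shocks both have width at most \(w\) at time \(t\). Consider the event that during \([t,\,t+1]\) the sites \(X(t)\pm w\) are still, there are no marks between them, and the arrows between them form a fixed sequence of right arrows that packs any configuration to the right. Its conditional probability is at least some \(c(w)>0\). The two shocks have the same heights at and beyond \(X(t)\pm w\), so on this event they agree everywhere at time \(t+1\), and ever after.

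 Given \(\beta>0\), choose \(w\) and \(t_0\) by \eqref{eq:main} so that at each time \(t\ge t_0\) both widths are at most \(w\) with probability at least \(1-\beta\). The probability \(z(t)\) that the shocks differ at time \(t\) then satisfies \(z(t+1)\le z(t)-c(w)(z(t)-\beta)\). Hence
 \begin{equation}
  z(t_0+k)\le\beta+(1-c(w))^k,\label{eq:coal}
 \end{equation}
 which proves the claim. Notice that the bound is uniform over any family of shocks whose initial widths are tight.

 \emph{Statement \ref{it:stat}.} For \(s\ge0\) let \(h^{(s)}\) start at time \(-s\) from \(\min(h^-(-s),\,h^+(-s))\), which has finite width, and drive it by the noise switched at \(X\). By \eqref{eq:palm} it is a shock when seen from \((X(-s),\,-s)\). For \(s'>s\), the width of \(h^{(s')}\) at time \(-s\) has the law of the width of \(h^{(0)}\) at time \(s'-s\), so these widths are tight. By \eqref{eq:coal}, for each \(t\),
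 \[
  \lim_{s\to\infty}\,\sup_{s'>s}\,\Pv^0\bigl\{h^{(s)}(t)\ne h^{(s')}(t)\bigr\}=0.
 \]
 There is therefore a limit \(h^*(t)\), which equals \(h^{(s)}(t)\) with probability tending to one. It is a function of the history up to time \(t\), and for \(t\ge0\) it is a shock. By \eqref{eq:palm}, its configuration \(\om^*(t)\) seen from \(X(t)\) is stationary. By \eqref{eq:shape}, \(Y(\om^*(t))\) is finite, and \(Y(\om^*(t))-X(t)\) is stationary too. Let \(\mu\) be the law of \(\om^*(0)\) seen from \(Y\); this is a stationary distribution for the process seen from \(Y\). By statement \ref{it:forget} every shock eventually equals \(h^*\). This gives both the convergence in total variation and the tightness of \(Y-X\).

 \emph{Statement \ref{it:exp}.} By \eqref{eq:main} we need \(\psi(n)\le C\e{-cn}\), where constants may now depend on \(\nu^\pm\). As \(\Pv^0\le C\Pv\), it suffices to check the inequalities of \(G_n(0)\), centred at the origin, under \(\Pv\). Let \(T=2^kn\) with \(k\ge0\). By assumption, w.o.p.\ \(h^\pm(-T)\) is within \(\ga T/20\) of a line of density \(\vr^\pm\) on \([-4T,\,4T]\). Apply Lemma \ref{lm:lines} at integer times, and a Poisson bound in between. It follows that w.o.p.\ \(h^\pm\) stays within \(3\ga T/20\) of this line on \([-T,\,T]\times[-T,\,0]\). As \(|J^\pm-\Hc(\vr^\pm)|\le\ga/20\), the left hand side in the definition of \(G_n(0)\) is then at most \(\ga T/2\) on this box. A union bound over \(k\) finishes the proof.
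\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:multi}]
 Let \(h\) and \(h^k\) be the heights of \(\om\) and \(\eta^k\), normalised so that \(h^1_0(0)=0\) and \(h(0)=h^k(0)\) on the \(k\)-th initial interval. By \eqref{eq:shape},
 \begin{equation}
  N^{-1}h^k_{\lfloor Nx\rfloor}(Nt)\to\la^k(x,\,t)\quad\text{in probability, locally uniformly in }(x,\,t).\label{eq:planes}
 \end{equation}
 Let \(A(t)\) be the claim of the theorem at time \(t\) for all \(k\) and \(I\), with equality of heights in place of occupation numbers. It implies the theorem, as \(I\) can be slightly enlarged. Clearly \(A(0)\) holds.

 The space-time region where \(\la^k\) is minimal is convex and contains an interval at time 0. So no new corners are born, and there are finitely many merging times. Let \(t'\) be 0 or a merging time, and \(t''\le\infty\) the next merging time. We assume \(A(t')\) and prove \(A(t)\) for \(t'<t\le t''\).

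 First let \(t<t''\). During \([t',\,t]\) the corners stay a positive distance apart. Divide \([Nt',\,Nt]\) into a fixed number of equal steps of length \(T\), so short that \(50T/N\) is below this distance. We claim that at each division time, with probability tending to one, \(h\) equals the appropriate \(h^k\) at all sites at distance at least \(\te T\) from the rescaled corners. At time \(Nt'\) this is \(A(t')\). For the induction step apply Lemma \ref{lm:shrink} at each corner to the two equilibria that meet there. Their densities differ by at least \(\de\). Condition (a) follows from \eqref{eq:planes}, (b) is the induction hypothesis, and (c) holds because the noise is common. The speed of the corner is within \(2\ga/\de<\te/4\) of \(v\), so the claim is reproduced near the corners. Away from them it is reproduced by Lemma \ref{lm:speed}. Since \(T/N\) can be made arbitrarily small, \(A(t)\) follows.

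 Finally let \(t=t''<\infty\). An interval \(I\) as in the theorem has positive distance from the corners at time \(t''\). For small \(s>0\), the function \(\la^k(\cdot,\,t''-s)\) is then strictly the smallest on the closed \(3s\)-neighbourhood of \(I\). Lemma \ref{lm:speed} and \(A(t''-s)\) give \(A(t'')\).
\end{proof}

\end{document}
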